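\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Syzygies of bounded rank and K\"ahler groups of positive deficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\setlength{\parskip}{.1 in}

\section{Introduction}

It has been known since the work of Gromov \cite{gromov} and Green-Lazarsfeld \cite{gl} that a compact K\"ahler manifold $X$ fibers over a curve of genus at least $2$ as soon as $\pi_1(X)$ can be presented by $k$ generators and $r$ relations with
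\begin{equation}\label{classical}
r\le k-2
\end{equation}
(cf. also \cite{amoros}, \cite{catanese2}). The \emph{deficiency} $\df(\Gamma)$ of a finitely presented group $\Gamma$ is the maximum of $k-r$ over all its finite presentations, so (\ref{classical}) says that
$$\df(\pi_1(X))\ge 2.$$
Kotschick \cite{kotschick} showed that under this hypothesis $\pi_1(X)$ is in fact equal to the orbifold fundamental group of a curve of genus at least $2$. The classification in deficiency one was left open there. In this paper we complete it:

\begin{theoremalpha}\label{kahler}
Let $X$ be a compact K\"ahler manifold. If
$$\df(\pi_1(X))\ge 1,$$
then there is a surjective holomorphic map with connected fibers from $X$ to a smooth curve $B$ of genus $g\ge 1$ which induces an isomorphism $\pi_1(X)\cong \pi_1^{orb}(B)$. In particular $\df(\pi_1(X))=2g-1$.
\end{theoremalpha}

Here, if $m_1,\ldots,m_p$ are the multiplicities of the multiple fibers, $\pi_1^{orb}(B)$ is the group
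$$\big\langle a_1,b_1,\ldots,a_g,b_g,c_1,\ldots,c_p~\big|~ [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_p,\ c_1^{m_1},\ldots,c_p^{m_p}\big\rangle .$$
Thus a \emph{K\"ahler group}, i.e. the fundamental group of a compact K\"ahler manifold, has deficiency one only if it is an orbifold group of genus one. For one-relator groups this was proved by Biswas-Mj \cite{bm}.

The existence of the fibration follows from a known argument based on the Castelnuovo-de Franchis Lemma. The issue is the kernel $N$ of the map $\pi_1(X)\rightarrow \pi_1^{orb}(B)$, about which one knows a priori only that it is finitely generated. In deficiency at least two the first $\ell^2$-Betti number of $\pi_1(X)$ is positive, and this forces $N$ to be finite. In deficiency one all $\ell^2$-Betti numbers may vanish, and such groups often do have infinite finitely generated normal subgroups of infinite index; the groups of fibered knots are examples. What lies behind Theorem \ref{kahler} is a description of all such subgroups:

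\begin{theoremalpha}\label{normal}
In a finitely presented group of positive deficiency, every finitely generated normal subgroup of infinite index is free.
\end{theoremalpha}

When the subgroup is infinite and finitely \emph{presented}, this follows from a theorem of Bieri \cite{bieri1} on groups of cohomological dimension two. When the quotient is infinite cyclic, it is the result by which Kochloukova \cite{kochloukova} settled Rapaport Strasser's conjecture on knot-like groups. For locally indicable groups it follows from the homological coherence theorem of Jaikin-Zapirain and Linton \cite{jl}. Their approach rests on the integrality of von Neumann dimensions (the Atiyah conjecture), which is not available for an unknown K\"ahler group.

Theorem \ref{normal} is in turn essentially the two-dimensional case of the following statement. We write $\cd_\QQ$ for the rational cohomological dimension and $b_i^{(2)}$ for the $\ell^2$-Betti numbers. A group $N$ is of type $FP_k(\QQ)$ if the trivial module $\QQ$ has a free $\QQ N$-resolution which is finitely generated in degrees at most $k$; for $k=1$ this means that $N$ is finitely generated. It is of type $FP(\QQ)$ if $\QQ$ has a resolution of finite length by finitely generated projective modules.

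\begin{theoremalpha}\label{drop}
Let $n\ge 1$, let $\Gamma$ be a finitely generated group with $\cd_\QQ\Gamma\le n$, and let $N$ be a normal subgroup of infinite index and of type $FP_{n-1}(\QQ)$. Assume that $b_n^{(2)}(N)<\infty$, which is automatic if $b_n^{(2)}(\Gamma)=0$. Then $N$ is of type $FP(\QQ)$ and
$$\cd_\QQ N\le n-1.$$
\end{theoremalpha}

To prove Theorem \ref{drop} we show that the $n$-th syzygy module $R$ of $\QQ$ over $\QQ N$ splits off from the free module which contains it, since otherwise its rank would be too large. An element of $R$ bounds a unique $n$-chain of $\Gamma$, and this chain has a support in $\Gamma/N$. Because $N$ is normal, syzygies can be pushed along any path in the Cayley graph of $\Gamma/N$ (\S2). Suppose that, as a syzygy is pushed to infinity, some part of its bounding chain stays behind. If the path is a \emph{recurrent} geodesic, then translates of that same part stay behind infinitely many times, each contributing the same positive amount to a von Neumann rank which is bounded in advance. So nothing stays behind, and comparing the two ends of the geodesic gives the splitting (\S3). The application to K\"ahler manifolds is in \S4.

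Several of these ideas have antecedents in the study of homomorphisms to $\ZZ$. Pushing cycles to infinity in the direction of a character is the mechanism behind the Bieri-Neumann-Strebel invariant \cite{bns}. Kochloukova \cite{kochloukova} combined it with a finiteness property of Novikov rings, and Fisher \cite{fisher} used two opposite directions to lower the cohomological dimension of a kernel. In the argument given here, the recurrent geodesic takes the place both of the character and of any integrality property of ranks.

\section{Pushing syzygies along geodesics}

In this section and the next, $n\ge 1$ is an integer, $\Gamma$ is a group with $\cd_\QQ\Gamma\le n$ generated by a finite set $S=S^{-1}$, and $N$ is a normal subgroup of infinite index and of type $FP_{n-1}(\QQ)$. We put $\Pi=\Gamma/N$, and denote by $\bar g\in\Pi$ the image of an element $g$ of $\Gamma$, or of a word in $S$. We give $\Pi$ the left invariant word metric defined by $S$, and write $|x|$ for the distance from $x$ to $1$. All modules are left modules.

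We fix a free resolution over $\QQ\Gamma$
$$0\longrightarrow C_n\overset{\partial}{\longrightarrow} C_{n-1}\longrightarrow\ldots\longrightarrow C_0\longrightarrow\QQ\longrightarrow 0,$$
whose terms may have infinite rank. (A projective resolution of length $n\ge1$ can be made free by Eilenberg's trick, cf. \cite{brown} VIII.2.) Fix also a basis of $C_n$. For $x\in\Pi$, let $C_n[x]$ be the $\QQ$-span of the elements $g\beta$, with $\bar g=x$ and $\beta$ in the basis. This is a free $\QQ N$-module, and
$$C_n=\bigoplus_{x\in\Pi}C_n[x],\qquad g\cdot C_n[x]=C_n[\bar g x].$$
We denote by $c_x$ the components of $c\in C_n$, and by $\Supp c$ the finite set of $x\in \Pi$ with $c_x\ne0$.

By the hypothesis on $N$ there is an exact sequence of $\QQ N$-modules
\begin{equation}\label{syzygy}
0\longrightarrow R\longrightarrow L_{n-1}\longrightarrow\ldots\longrightarrow L_0\longrightarrow\QQ\longrightarrow0
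\end{equation}
with all $L_i$ free of finite rank. We regard the $n$-th syzygy module $R$ as a submodule of $L_{n-1}$, and denote by $d$ the rank of $L_{n-1}$. The induced modules decompose according to cosets:
$$\widetilde L_i:=\QQ\Gamma\otimes_{\QQ N}L_i=\bigoplus_{x\in\Pi}L_i^x,\qquad \widetilde R:=\QQ\Gamma\otimes_{\QQ N}R=\bigoplus_{x\in\Pi}R^x .$$
Since $N$ is normal, for each $x$ the modules $R^x$ and $L^x_i$ form a sequence of $\QQ N$-modules obtained from (\ref{syzygy}) by twisting with an automorphism of $N$. In particular this sequence is again exact, and $L^x_{n-1}$ is free of rank $d$. For $x=1$ we recover (\ref{syzygy}).

Choose a $\QQ N$-linear chain map $f:L_\bullet\rightarrow C_\bullet$ over the identity of $\QQ$, and extend it $\Gamma$-linearly to $\widetilde L_\bullet$. For $z\in\widetilde R$ the element $f(z)\in C_{n-1}$ is a boundary, and $\partial$ is injective on $C_n$. Hence there is a unique $\Gamma$-linear map
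$$\Phi:\widetilde R\longrightarrow C_n\quad\text{with}\quad \partial\Phi(z)=f(z).$$

\begin{lemma}\label{push}
There exist an integer $\rho\ge0$ and, for each $s\in S$, $\Gamma$-linear maps $\pi_s:\widetilde L_{n-1}\rightarrow\widetilde L_{n-1}$ and $h_s:\widetilde L_{n-1}\rightarrow C_n$ such that, for all $x\in\Pi$:

\noindent
(i) $\pi_s(L_{n-1}^x)\subseteq L_{n-1}^{x\bar s}$ and $\pi_s(R^x)\subseteq R^{x\bar s}$.

\noindent
(ii) $\Phi(z)=h_s(z)+\Phi(\pi_s z)$ for all $z\in\widetilde R$.

\noindent
(iii) Every element of $h_s(L^x_{n-1})$ is supported within distance $\rho$ of $x$.
\end{lemma}
\begin{proof}
Choose a $\QQ N$-linear chain map $\pi_s:L^1_\bullet\rightarrow L^{\bar s}_\bullet$ over the identity of $\QQ$, and extend it $\Gamma$-linearly. This gives (i). The chain maps $f$ and $f\pi_s$ from $L^1_\bullet$ to $C_\bullet$ both lift the identity of $\QQ$, so they are homotopic. Let $h_s:L^1_{n-1}\rightarrow C_n$ be the last component of a homotopy, again extended $\Gamma$-linearly. For $z\in R$ we get $f(z)-f(\pi_sz)=\partial h_s(z)$, and (ii) follows from the injectivity of $\partial$. Finally, $L^1_{n-1}$ is finitely generated, $S$ is finite, and the action of $N$ preserves supports. So (iii) holds for $x=1$ and some $\rho$, and then for all $x$ by translation.
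\end{proof}

For a word $w=s_1\cdots s_\ell$ in $S$ we set
$$\pi_w:=\pi_{s_\ell}\circ\cdots\circ\pi_{s_1},\qquad h_w:=\sum_{k=0}^{\ell-1}h_{s_{k+1}}\circ\pi_{s_1\cdots s_k}.$$
Then $\pi_w$ maps $R^x$ to $R^{x\bar w}$, and iterating Lemma \ref{push}(ii) gives
\begin{equation}\label{telescope}
\Phi(z)=h_w(z)+\Phi(\pi_wz)\quad\text{for all } z\in\widetilde R.
\end{equation}
By Lemma \ref{push}(iii), on $L^x_{n-1}$ the summand of index $k$ in $h_w$ takes values supported within distance $\rho$ of $x\bar s_1\cdots\bar s_k$.

\begin{remark}
For $n=2$ one can take for $L^x_\bullet$ the chain complex of the copy of the Cayley graph of $N$ drawn on the coset $x$. Then $\pi_s$ slides loops from one coset to the next along the edges labeled $s$, and $h_s$ is the cylinder swept out in the process.
\end{remark}

\begin{definition}
A word $s_1\cdots s_\ell$ in $S$ is \emph{geodesic} if $|\bar s_1\cdots\bar s_\ell|=\ell$. An infinite word is geodesic if all its finite subwords are. A \emph{recurrent ray} is a geodesic word $\omega=s_1s_2\cdots$ in which each initial segment $\omega_\ell:=s_1\cdots s_\ell$ occurs as a subword infinitely many times.
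\end{definition}

\begin{lemma}\label{line}
There is a geodesic word $(s_k)_{k\in\ZZ}$ such that both $s_1s_2s_3\cdots$ and $s_0^{-1}s_{-1}^{-1}s_{-2}^{-1}\cdots$ are recurrent rays.
\end{lemma}
\begin{proof}
This is Birkhoff's recurrence argument. The geodesic words form a closed shift-invariant subset of the compact space $S^\ZZ$. It is nonempty by compactness, since the infinite group $\Pi$ has geodesic words of every length. Let $\Omega$ be a minimal nonempty closed shift-invariant subset of it, and let $(s_k)\in\Omega$. If $w$ is a finite subword of $(s_k)$, the elements of $\Omega$ which do not contain $w$ form a proper closed invariant subset, which is therefore empty. By compactness there is an $m$ such that $w$ occurs in every block of length $m$ of every element of $\Omega$. Thus $w$ occurs in $(s_k)$ arbitrarily far to the right and to the left.
\end{proof}

\section{Ranks of syzygies and the dimension of normal subgroups}

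A finite family of elements $u_1,\ldots,u_k$ of a free $\QQ N$-module has a von Neumann rank $\rk(u_1,\ldots,u_k)$, which is a nonnegative real number. The properties that we need are collected in the Appendix. We begin with an upper bound.

\begin{lemma}\label{upper}
For any $x\in\Pi$ and any $z_1,\ldots,z_k\in R^x$ we have
$$\rk\big(\Phi(z_1),\ldots,\Phi(z_k)\big)\le d+b_n^{(2)}(N),$$
where the rank is taken over $N$.
\end{lemma}
\begin{proof}
The elements $\partial\Phi(z_i)=f(z_i)$ lie in the image of the free $\QQ N$-module $L^x_{n-1}$ of rank $d$, so their rank is at most $d$ by Lemma \ref{rank}(b). Since $C_\bullet$ is also a free resolution over $\QQ N$, Lemma \ref{betti}(a) says that applying $\partial$ lowers the rank by at most $b_n^{(2)}(N)$.
\end{proof}

The main point is that, along a recurrent ray, the last term in (\ref{telescope}) eventually vanishes at any given point of $\Pi$.

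\begin{proposition}\label{key}
Assume that $b_n^{(2)}(N)<\infty$, and let $\omega=s_1s_2\cdots$ be a recurrent ray. Then
$$\Phi(z)_y=h_{\omega_\ell}(z)_y$$
for all $z\in R$, all $y\in\Pi$ and all $\ell>|y|+\rho$.
\end{proposition}
\begin{proof}
Fix $z$, $y$ and $\ell$. By (\ref{telescope}) we have to show the vanishing of
$$c:=\Phi(\pi_{\omega_\ell}z)_y\in C_n[y].$$
Note first that
\begin{equation}\label{stable}
\Phi(\pi_wz)_y=c\quad\text{for every finite geodesic word $w$ beginning with }\omega_\ell.
\end{equation}
Indeed, by (\ref{telescope}) the difference $\Phi(\pi_{\omega_\ell}z)-\Phi(\pi_wz)$ is the sum of the summands of $h_w(z)$ of index at least $\ell$. Each of these is supported within distance $\rho$ of an element of length at least $\ell>|y|+\rho$, and so has no component at $y$.

Write $g_j=s_1\cdots s_j\in\Gamma$ and $x_j=\bar g_j$, so that the distance from $x_i$ to $x_j$ is $|i-j|$. Choose $D\ge\rho$ such that $\Phi(z)$ is supported within distance $D$ of $1$. Let $k\ge1$ be arbitrary. By recurrence there are integers $0\le j_1<\ldots<j_k$ with
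$$s_{j_a+1}\cdots s_{j_a+\ell}=\omega_\ell\ \text{ as words},\qquad j_{a+1}-j_a>|y|+D.$$
Put $m=j_k+\ell$ and $w_a=s_{j_a+1}\cdots s_m$. We translate $z$ to each of the points $x_{j_a}$, and push it from there to $x_m$:
$$z_a:=\pi_{w_a}(g_{j_a}z)=g_{j_a}\pi_{w_a}(z)\in R^{x_m},\qquad u_a:=\Phi(z_a).$$
Consider the components of the $u_a$ at the points $y_a:=x_{j_a}y$. By (\ref{stable}) and $\Gamma$-linearity,
\begin{equation}\label{diagonal}
(u_a)_{y_a}=g_{j_a}c .
\end{equation}
On the other hand, (\ref{telescope}) gives
$$u_b=g_{j_b}\Phi(z)-h_{w_b}(g_{j_b}z),$$
so $u_b$ is supported within distance $D$ of the set $\{x_j~|~j\ge j_b\}$. For $a<b$, the distance from $y_a$ to this set is at least $j_b-j_a-|y|>D$. Hence
\begin{equation}\label{triangular}
(u_b)_{y_a}=0\quad\text{for } a<b.
\end{equation}

Suppose that $c\neq0$. Then (\ref{diagonal}) and (\ref{triangular}) show that the $y_a$ are distinct, and that the components of $u_1,\ldots,u_k$ in $C_n[y_1]\oplus\cdots\oplus C_n[y_k]$ form a block triangular matrix over $\QQ N$ with diagonal blocks $g_{j_a}c$. Multiplication by $g_{j_a}$ is a bijection $C_n[y]\rightarrow C_n[y_a]$, semilinear with respect to an automorphism of $N$. Therefore $\rk(g_{j_a}c)=\rk(c)>0$ by Lemma \ref{rank}(a). Combining Lemma \ref{rank}(c) with Lemma \ref{upper}, we obtain
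$$k\cdot\rk(c)\le\rk(u_1,\ldots,u_k)\le d+b_n^{(2)}(N).$$
As $k$ is arbitrary, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drop}]
The assertion about $b_n^{(2)}(\Gamma)$ is Lemma \ref{betti}(b). Take a geodesic word as in Lemma \ref{line}, and let $(x_j)_{j\in\ZZ}$ be the path in $\Pi$ given by $x_0=1$ and $x_j=x_{j-1}\bar s_j$. Let $z\in R$ and $y\in\Supp\Phi(z)$. Applying Proposition \ref{key} to each of the two recurrent rays, we see that $y$ lies within distance $\rho$ of some $x_i$ with $i\ge0$, and also of some $x_{-j}$ with $j\ge 0$. Then $i+j\le2\rho$, so one of $i,j$ is at most $\rho$, and $|y|\le2\rho$. This bound does not depend on $z$. Consequently, for $w=s_1\cdots s_{3\rho+1}$, Proposition \ref{key} shows that the $\QQ N$-linear map
$$\Psi:L_{n-1}\longrightarrow C_n,\qquad \Psi(v):=\sum_{|y|\le2\rho}h_w(v)_y$$
agrees with $\Phi$ on $R$.

Now choose a $\QQ N$-linear chain map $f'$ from $C_\bullet$ to the exact sequence (\ref{syzygy}), over the identity of $\QQ$. Its last component $f'_n:C_n\rightarrow R$ satisfies $f'_n\Phi(z)=f'f(z)$ for $z\in R$. The composition $f'f$ is homotopic to the identity, as a map from $L_\bullet$ to (\ref{syzygy}). The last component $\eta:L_{n-1}\rightarrow R$ of a homotopy satisfies $z=f'f(z)+\eta(z)$ for $z\in R$. It follows that
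$$f'_n\Psi+\eta:L_{n-1}\longrightarrow R$$
is a retraction. Hence $L_{n-1}/R$ is finitely generated and projective, and replacing $L_{n-1}$ by it in $L_\bullet$ gives a resolution of $\QQ$ of length $n-1$ by finitely generated projective modules.
\end{proof}

\begin{corollary}\label{surface}
Let $\Gamma$ be a finitely generated group with $\cd_\QQ\Gamma\le2$ and $b_2^{(2)}(\Gamma)=0$, and let $N$ be a finitely generated normal subgroup. If $\Gamma/N$ contains the fundamental group $\Pi_0$ of a closed orientable surface of positive genus, then $N$ is finite.
\end{corollary}
\begin{proof}
By Theorem \ref{drop}, $N$ is of type $FP(\QQ)$ with $\cd_\QQ N\le1$. Suppose that $N$ is infinite. Then $\cd_\QQ N=1$, and therefore $H^1(N,\QQ N)\neq0$ (cf. \cite{brown} VIII.6.7). Let $\Gamma_0\subseteq \Gamma$ be the preimage of $\Pi_0$. The Hochschild-Serre spectral sequence and Poincar\'e duality for $\Pi_0$ give
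$$H^3(\Gamma_0,\QQ\Gamma_0)\cong H^2\big(\Pi_0,H^1(N,\QQ\Gamma_0)\big)\cong H_0\big(\Pi_0,H^1(N,\QQ\Gamma_0)\big).$$
The cohomology of $N$ commutes with direct sums, so $H^1(N,\QQ\Gamma_0)$ is a direct sum of copies of $H^1(N,\QQ N)$, permuted simply transitively by $\Pi_0$. The right hand side is thus isomorphic to $H^1(N,\QQ N)\ne0$, which contradicts $\cd_\QQ\Gamma_0\le2$.
\end{proof}

\section{The deficiency of the fundamental group of a compact K\"ahler manifold}

From now on $\Gamma$ is a finitely presented group, and $Y$ is the $2$-complex of a presentation realizing its deficiency. We have $\chi(Y)=1-\df(\Gamma)$ and $b_2(Y)\ge b_2(\Gamma)$, whence the familiar inequality
\begin{equation}\label{morse}
\df(\Gamma)\le b_1(\Gamma)-b_2(\Gamma).
\end{equation}
The following lemma places us in the setting of the previous section. Its second part is a standard application of $\ell^2$-Betti numbers, cf. \cite{hillman}.

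\begin{lemma}\label{aspherical}
Assume that $\df(\Gamma)\ge1$.

\noindent
(i) $\Gamma$ has no nontrivial finite normal subgroup.

\noindent
(ii) If $\Gamma$ has a nontrivial finitely generated normal subgroup $N$ of infinite index, then $Y$ is aspherical, $\chi(Y)=0$ and $b_2^{(2)}(\Gamma)=0$.
\end{lemma}
\begin{proof}
If the presentation has $k$ generators and $r\le k-1$ relations, the cellular chains of the universal cover of $Y$ form an exact sequence
\begin{equation}\label{cells}
0\longrightarrow\pi_2(Y)\longrightarrow(\ZZ\Gamma)^r\longrightarrow(\ZZ\Gamma)^k\longrightarrow\ZZ\Gamma\longrightarrow\ZZ\longrightarrow0.
\end{equation}

\noindent
(i) Let $F$ be a finite normal subgroup, and let $e=\frac{1}{|F|}\sum_{g\in F}g$, a central idempotent of $\QQ\Gamma$. Put $A=(1-e)\QQ\Gamma$ and $P=(1-e)(\pi_2(Y)\otimes\QQ)$. From (\ref{cells}) we get an exact sequence
$$0\longrightarrow P\longrightarrow A^r\longrightarrow A^k\longrightarrow A\longrightarrow0,$$
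which splits since $A$ is projective. Thus $A^{r+1}\cong P\oplus A^k$. Adding $(e\QQ\Gamma)^{r+1}$ to both sides and using $k\ge r+1$, we see that $P\oplus(\QQ\Gamma)^{r+1}$ is a quotient of $(\QQ\Gamma)^{r+1}$. By Lemma \ref{rank}(d) we have $P=0$, so $F$ acts trivially on the torsion-free abelian group $\pi_2(Y)$. Suppose that $F$ has a subgroup $F_0$ of prime order. The three middle terms of (\ref{cells}) are free over $\ZZ F_0$, so in Tate cohomology
$$0\neq\widehat H^0(F_0,\ZZ)\cong\widehat H^3(F_0,\pi_2(Y))\cong\widehat H^1(F_0,\pi_2(Y))={\rm Hom}(F_0,\pi_2(Y))=0.$$
This is absurd, hence $F$ is trivial.

\noindent
(ii) By (i), $N$ is infinite. Gaboriau's theorem (\cite{gaboriau}, Th\'eor\`eme 6.8) states that a group with an infinite normal subgroup $N$ of infinite index and with $b_1^{(2)}(N)<\infty$ has vanishing first $\ell^2$-Betti number. It applies here since $N$ is finitely generated. As $b_0^{(2)}(\Gamma)=0$ as well, the Euler-Poincar\'e formula shows that $\chi(Y)$ is the von Neumann dimension of the kernel of the boundary map $\ell^2(\Gamma)^r\rightarrow\ell^2(\Gamma)^k$. But $\chi(Y)\le0$, so $\chi(Y)=0$ and this kernel is zero. It contains $\pi_2(Y)$, so $Y$ is aspherical and $b_2^{(2)}(\Gamma)=0$.
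\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Let $N\ne 1$ be a finitely generated normal subgroup of infinite index. By Lemma \ref{aspherical}, $\Gamma$ is torsion-free, $\cd_\QQ\Gamma\le2$ and $b_2^{(2)}(\Gamma)=0$. Theorem \ref{drop} gives $\cd_\QQ N\le1$. By Dunwoody's theorem \cite{dunwoody}, a group of rational cohomological dimension at most one acts on a tree with finite stabilizers. Being torsion-free, $N$ is free.
\end{proof}

The K\"ahler hypothesis enters only through the next statement. It is known (cf. \cite{amoros}, \cite{catanese2}, \cite{kotschick}), and we recall the argument.

\begin{lemma}\label{fibration}
A compact K\"ahler manifold $X$ with $\df(\pi_1(X))\ge1$ has a surjective holomorphic map with connected fibers onto a smooth curve of positive genus.
\end{lemma}
\begin{proof}
Put $\Gamma=\pi_1(X)$ and $b_1(\Gamma)=2q$. By (\ref{morse}) we have $q\ge1$. If $q=1$ we take the Stein factorization of the Albanese map. Assume then that $q\ge2$ and that there is no fibration as in the statement, so in particular $\dim X\ge2$. By the Castelnuovo-de Franchis Lemma (cf. \cite{catanese1}), $\alpha\wedge\beta\neq0$ for any two linearly independent holomorphic $1$-forms $\alpha,\beta$. If $\kappa$ is a K\"ahler form, it follows that
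$$\int_X\alpha\wedge\bar\beta\wedge\beta\wedge\bar\alpha\wedge\kappa^{\dim X-2}\neq0,$$
so the cohomology class of $\alpha\wedge\bar\beta$ is nonzero. So is the class of $\alpha\wedge\bar\alpha$ for $\alpha\ne0$. Thus the product $H^{1,0}(X)\otimes H^{0,1}(X)\rightarrow H^{1,1}(X)$ kills no nonzero decomposable tensor, and by Hopf's lemma its image has dimension at least $2q-1$. Products of $1$-forms also give nonzero classes of types $(2,0)$ and $(0,2)$. All these classes come from $H^2(\Gamma,\CC)$, hence $b_2(\Gamma)\ge2q+1$. This contradicts (\ref{morse}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler}]
Let $X\rightarrow B$ be the fibration given by Lemma \ref{fibration}, with general fiber $F$. Define the multiplicity of a fiber to be the greatest common divisor of the multiplicities of its components. There is then an exact sequence
\begin{equation}\label{orbifold}
\pi_1(F)\longrightarrow\pi_1(X)\longrightarrow\pi_1^{orb}(B)\longrightarrow1
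\end{equation}
(cf. \cite{catanese3} \S4). The kernel $N$ of the second map is therefore finitely generated. As $B$ has positive genus, $\pi_1^{orb}(B)$ has a subgroup of finite index which is the fundamental group of a closed orientable surface of positive genus. If $N$ were nontrivial, then by Lemma \ref{aspherical}(ii) we could apply Corollary \ref{surface} and conclude that $N$ is finite. This contradicts Lemma \ref{aspherical}(i), so $\pi_1(X)\cong\pi_1^{orb}(B)$.

Finally, the presentation in the Introduction shows that this group has deficiency at least $2g-1$. Its Betti numbers are $b_1=2g$ and $b_2=1$, so equality holds by (\ref{morse}).
\end{proof}

\section{Further results and remarks}

\noindent
{\bf K\"ahler groups of dimension two.}
It follows from Theorem \ref{kahler} that if a K\"ahler group is the fundamental group of a finite aspherical $2$-complex $Y$ with $\chi(Y)\le0$, then it is a surface group. The same method gives a version which does not require a finite complex.

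\begin{corollary}\label{twodim}
Let $X$ be a compact K\"ahler manifold whose fundamental group $\Gamma$ satisfies $\cd_\QQ\Gamma\le2$, $b_1(\Gamma)>0$ and $b_2^{(2)}(\Gamma)=0$. Then $X$ fibers over a curve $B$ of positive genus in such a way that $\Gamma\rightarrow\pi_1^{orb}(B)$ has finite kernel.
\end{corollary}
\begin{proof}
Since $H^4(\Gamma,\CC)=0$, the class of $\alpha\wedge\beta\wedge\bar\alpha\wedge\bar\beta$ vanishes for all holomorphic $1$-forms $\alpha,\beta$, and so $\alpha\wedge\beta=0$. The Albanese image of $X$ is therefore a curve. We take the Stein factorization, and apply Corollary \ref{surface} to (\ref{orbifold}).
\end{proof}

We do not know whether the hypothesis on $b_2^{(2)}(\Gamma)$ can be removed. This cannot be done by group theory alone: the construction of Rips \cite{rips} gives torsion-free two-dimensional groups which map onto a surface group with infinite finitely generated kernel.

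\noindent
{\bf The quotient in Theorem \ref{normal}.}
Let $\Gamma$ have positive deficiency, and let $N\ne1$ be a finitely generated normal subgroup of infinite index. Once $N$ is known to be free, a theorem of Bieri on groups of cohomological dimension two (\cite{bieri2} \S8) shows that $\Gamma/N$ has a free subgroup $\Pi_0$ of finite index. By Lemma \ref{aspherical} we have $\chi(N)\cdot\chi(\Pi_0)=0$. Hence \emph{either $N$ is infinite cyclic and $\Gamma/N$ is virtually free, or $N$ is free and $\Gamma/N$ is virtually cyclic}. The group of the trefoil knot exhibits both cases, through its center and its commutator subgroup.

\noindent
{\bf Sharpness.}
Theorem \ref{normal} fails in deficiency zero, as shown by $\ZZ^2\subset\ZZ^3$. It also fails without finite generation, as shown by the normal subgroup $\ZZ[1/2]$ of $\langle a,t~|~tat^{-1}=a^2\rangle$. In Theorem \ref{drop} the $\ell^2$-hypothesis is needed. Indeed, consider the product of two free groups of rank two, and the homomorphism to $\ZZ$ sending all four generators to $1$. Its kernel is finitely generated and contains $\ZZ^2$.

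\section{Appendix: the von Neumann rank}

Let $G$ be a countable group. An $a\times b$ matrix $M$ over $\QQ G$ acts by right multiplication on row vectors, and defines a bounded $G$-equivariant operator $\ell^2(G)^a\rightarrow\ell^2(G)^b$. Its \emph{rank} $\rk M$ is the von Neumann dimension of the closure of the image. The kernel then has dimension $a-\rk M$. We refer to \cite{luck} \S1.1 for von Neumann dimension; in particular it is additive, and vanishes only on the zero module.

\begin{lemma}\label{rank}
(a) If $M\ne0$ then $\rk M>0$. Applying an automorphism of $G$ to the entries of $M$ does not change its rank.

\noindent
(b) If $M_1$ has $b$ columns and $M_2$ has $b$ rows, then
$$\rk M_1-(b-\rk M_2)\le\rk(M_1M_2)\le\min\{\rk M_1,\rk M_2\}\le b.$$

\noindent
(c) The rank of a matrix is at least that of any submatrix. The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks.

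\noindent
(d) {\rm (Kaplansky)} A surjective endomorphism of $(\QQ G)^a$ is injective.
\end{lemma}
\begin{proof}
Part (a) is immediate from the definition, while (b) and (c) follow from additivity as in linear algebra. In (d), the matrix $M$ of the endomorphism satisfies $M'M=1$ for some $M'$, so $\rk M=a$ by (b). Its kernel on $\ell^2(G)^a$ has dimension zero, and hence is zero.
\end{proof}

For elements $u_1,\ldots,u_k$ of a free $\QQ G$-module, we define $\rk(u_1,\ldots,u_k)$ as the rank of the matrix whose rows are their coordinates in a basis, keeping any finite set of columns which includes the nonzero ones. The matrices obtained from two bases are right multiples of each other, so by (b) the choice is irrelevant.

\begin{lemma}\label{betti}
Let $0\rightarrow C_n\overset{\partial}{\rightarrow} C_{n-1}\rightarrow\ldots\rightarrow C_0\rightarrow\QQ\rightarrow 0$ be a free resolution over $\QQ G$, with $n\ge1$.

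\noindent
(a) For any $u_1,\ldots,u_k\in C_n$ we have
$$\rk(u_1,\ldots,u_k)\le\rk(\partial u_1,\ldots,\partial u_k)+b_n^{(2)}(G).$$

\noindent
(b) If $b_n^{(2)}(G)=0$, then $b_n^{(2)}(H)=0$ for every subgroup $H\subseteq G$.
\end{lemma}
\begin{proof}
By definition, $b_n^{(2)}(G)$ is the dimension of the kernel of $\partial$ after tensoring with the group von Neumann algebra. Dimension is continuous under directed unions, and for finite matrices it can be computed on $\ell^2(G)$ (\cite{luck}, Theorems 6.7 and 6.24). Therefore
\begin{equation}\label{sup}
b_n^{(2)}(G)=\sup\big\{a-\rk(\partial\beta_1,\ldots,\partial\beta_a)\big\},
\end{equation}
where $\{\beta_1,\ldots,\beta_a\}$ runs over the finite subsets of a basis of $C_n$. For (a), choose such a subset whose span contains the $u_i$, and apply the first inequality in Lemma \ref{rank}(b).

For (b), formula (\ref{sup}) shows that $\partial$ is injective on each finite sum $\bigoplus_i\ell^2(G)\beta_i$. A basis of $C_n$ over $\QQ H$ is given by the elements $g\beta$, with $g$ running over representatives of $H\backslash G$. The $\ell^2(H)$-span of finitely many of these lies in one of the sums above, so $\partial$ is injective on it as well. We conclude by (\ref{sup}) applied to $H$.
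\end{proof}

\end{document}
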